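\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\sh}{\mathrm{sh}}

\title{The uniform compressed word problem in braid groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that two braids given by straight-line programs can be compared in
the Dehornoy order in deterministic polynomial time, with the number of strands
part of the input. It follows that the word problem for the free left
self-distributive system on one generator is solvable in deterministic
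polynomial time.
\end{abstract}

\section{Introduction}

The compressed word problem is known to be solvable in polynomial time in free
groups \cite{Loh06}, in hyperbolic groups \cite{HLS}, and in groups hyperbolic
relative to free abelian subgroups \cite{HR}. For the braid group $B_n$,
linearity \cite{Big,Kra} gives a randomised algorithm \cite{Loh14}. We give a
deterministic algorithm, which is polynomial in $n$ as well, and which also
decides the order.

\begin{theoremA}\label{thm:A}
Given $n$ and a straight-line program of size $N$ over the Artin generators of
$B_n$ and their inverses, we can decide whether the braid that it defines is
trivial, positive or negative in the Dehornoy order, deterministically and in
time polynomial in $n+N$.
\end{theoremA}

The dependence on $n$ matters for the following application. Consider terms in
one variable modulo the left self-distributive law $x(yz)=(xy)(xz)$. They form
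the free LD-system on one generator, which Laver identified with the algebra
generated by a rank-to-rank elementary embedding \cite{Lav}. By results of
Laver and Dehornoy \cite{Lav,Deh94}, it is linearly ordered by iterated left
division and has solvable word problem. The published solutions are surveyed in
\cite{Deh17}. The most efficient of them expands a term into a braid word,
which can be exponentially long.

\begin{theoremA}\label{thm:B}
The word problem and the linear order of the free LD-system on one generator
are decidable in deterministic polynomial time. This remains true if terms are
given with shared subterms.
\end{theoremA}

We represent a braid by a compressed sequence of train track splits. The
sequence for a product is assembled from polynomially many pieces of the
sequences for its factors, together with short corrections. This way of
controlling size is the one used in \cite{Loh06,HLS,HR}. Here, however, we
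cannot search through all corrections of bounded size, because the bounds grow
with $n$. Moreover, a short correction at one end of a splitting sequence can
insert or delete exponentially many splits. The main new point is that such
splits never change the direction in which a switch is turning. So we can
compare sequences through \emph{codes} that record only the changes of
direction, and a correction alters these codes in few places, up to renaming.

We use several ideas from elsewhere. Splitting sequences up to commutation were
studied by Hamenst\"adt \cite{Ham}. Their symmetry under reversal comes from
the veering triangulations of Agol \cite{Agol}, in Gu\'eritaud's description by
maximal rectangles \cite{Gue}, and our sections are those of \cite{MT}. We
prove the version with boundary that we need. The simultaneous splitting of two
tracks with shared branches appears in the work of Bell and Schleimer \cite{BS}
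on the ordinary word problem.

Planarity of the surface is used in Proposition~\ref{prop:base}, and we make no
claim about other mapping class groups, or about LD-terms in several variables.

Section~\ref{sec:defs} fixes notation, and Section~\ref{sec:slp} contains the
results on compressed words. The geometry of splitting sequences is developed
in Section~\ref{sec:geom}, and operations on their compressed descriptions in
Section~\ref{sec:constr}. Section~\ref{sec:cancel} deals with cancellation, and
the two theorems are proved in Section~\ref{sec:final}.

\section{Definitions and notation}\label{sec:defs}

All polynomials and implied constants are independent of $n$.

\subsection{Words and straight-line programs}
Subwords are contiguous. The \emph{Parikh vector} of a word lists the number of
occurrences of each letter. A \emph{straight-line program} (SLP) is a list of
instructions, each defining a word as a letter or as the concatenation of two
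earlier words. We use two standard facts, which hold with the alphabet as part
of the input; see \cite{Loh14,Sch}.
\begin{itemize}
\item[(P1)] The longest common prefix of two words given by SLPs can be found in
polynomial time \cite{Pla}, even if instructions may also take subwords
\cite{Hag}.
\item[(P2)] From an SLP for a word in a free group, or for an edge path in a
graph, we can compute in polynomial time an SLP for its free reduction
\cite{Loh06}.
\end{itemize}

\subsection{The surface and its triangulations}
We may assume that $n\ge3$. Let $S$ be a disc with $n$ holes, with outer
boundary $C_0$ and inner boundaries $C_1,\dots,C_n$. Mark opposite points
$p_i,q_i$ on each $C_i$. Let $G=\mathbb Z^n\rtimes B_n$ be the group of mapping
classes that fix $C_0$ pointwise and permute the other $C_i$, respecting their
parametrisations. Let $\rho$ be a half turn of all the boundary circles,
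supported near the boundary. It exchanges $p_i$ with $q_i$ and commutes
with $G$.

A \emph{triangulation of type $p$} is a maximal system $x$ of disjoint,
non-isotopic, essential arcs with ends at the points $p_i$. It has $3n-1$
triangles and $5n-1$ arcs, including a \emph{peripheral} arc parallel to each
$C_i$. A \emph{flip} replaces a non-peripheral arc by the other diagonal of the
surrounding quadrilateral. The dual graph $\Gamma_x$ has a trivalent vertex in
each triangle and an edge across each arc; the edges across the peripheral arcs
end at the points $q_i$. Type $q$ is defined symmetrically. If $x$ and $y$ have
opposite types, then the arcs of $y$ are reduced paths in $\Gamma_x$, and a
\emph{subpath of $y$} is a subpath of one of them, in either direction.

A triangulation is \emph{given relative to $x$} if we have SLPs for paths in
$x\cup\partial S$ that are homotopic to its arcs. Paths can be transferred by a
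substitution through a flip, through a power of a Dehn twist about a short
curve, or between two cell decompositions that are drawn together on $S$. So a
chain of polynomially many such steps, with binary exponents, yields SLPs of
polynomial size.

\subsection{Train tracks}
We refer to \cite{PH} for train tracks, train paths, measures and carrying. Our
tracks are trivalent, and may end on $\partial S$ at \emph{stops}. A switch has
a \emph{large} half-branch, towards which it \emph{points}, and two small ones,
called \emph{left} and \emph{right} as seen when looking in that direction. The
half-branch at a stop counts as large. A branch is large if both its halves
are, and it can then be \emph{split}.

Suppose first that its ends are switches $s,t$. In a split of \emph{type} $\sL$,
each of $s,t$ keeps its left half-branch and hands its right half-branch to the
other switch, where it becomes large. The old branch is replaced by a new one,
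which is the right half-branch of both switches. Type $\sR$ is the mirror image.
The remaining splits have type $\sE$ and are called \emph{exits}. If just one
end is a stop, then the switch at the other end is removed, and its small
half-branches end at two stops. If both ends are stops, then the branch is
declared \emph{finished}, and is not split again. Splits of distinct large
branches commute.

Let $\tau_x$ be the track obtained from $\Gamma_x$ by replacing each trivalent
vertex by a triangle with three cusps, called a \emph{trigon}. It has $9n-3$
switches, and its train paths are the reduced paths of $\Gamma_x$. Hence
homotopic closed train paths coincide, in $\tau_x$ and in every track obtained
from it by splitting.

\section{Some results on straight-line programs}\label{sec:slp}

By a \emph{program} we mean a list of instructions, each of which defines a word
as a power of a letter, or from earlier words by concatenation, taking a
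subword, reversal, or applying a substitution that sends each letter to a word
of length at most $2$. The alphabet is listed explicitly, and integers are
written in binary.

\begin{lemma}\label{lem:query}
For a word defined by a program, we can find in polynomial time the letter in a
given position, the Parikh vector of a given subword, and the position of the
$k$-th occurrence of a letter from a given set.
\end{lemma}
\begin{proof}
These are special cases of the following query: given non-negative weights on
the letters and a bound $h$, find the Parikh vector of the longest prefix (or
suffix) of weight at most $h$, and the next letter. Process the instructions in
order, recording the Parikh vector of each word and of the parts discarded in
taking subwords. Each query then reduces to a single query on an earlier word.
For a substitution $\phi$, that query gives a letter $a$ the weight of
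$\phi(a)$. All numbers have polynomially many bits.
\end{proof}

Now let the letters be tuples whose first entry is one of $d$ \emph{names}. A
\emph{renaming program} is a program without reversals whose substitutions
only permute the names.

\begin{lemma}\label{lem:lcp}
The longest common prefix of two words defined by renaming programs can be
found in polynomial time.
\end{lemma}
\begin{proof}
We use Baker's encoding \cite{Bak}: replace each name by the distance back to
its previous occurrence, or by $0$ if there is none. Renaming does not change
the encoding. The encoding of a concatenation or subword is the concatenation
or subword of the encodings, altered in at most $d$ positions, which we find by
Lemma~\ref{lem:query}. So (P1) applies to the encodings. Two prefixes are equal
precisely when their encodings agree and their names agree at the at most $d$
positions encoded by $0$.
\end{proof}

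\begin{definition}
Let $w$ be a word whose letters are pairs $(t,\epsilon)$, with $t$ a name and
$\epsilon\in\{\sL,\sR,\sE\}$. A \emph{run} is a maximal subword on which
$\epsilon$ is constant, and the first letter of a run is a \emph{turning
letter}. The \emph{code} of $w$ has an entry $(t,\epsilon,k)$ for each turning
letter $(t,\epsilon)$, where $k$ is the number of letters with name $t$ in the
preceding run ($k=0$ for the first run).
\end{definition}

Let $u,u'$ be subwords of such words $w,w'$. We call $u'$ a \emph{variant} of
$u$ if, after some letters have been deleted from each, they differ only by a
permutation of the names, and no deleted letter has the same name as a turning
letter in its own subword. In particular no turning letter is deleted.

\begin{lemma}\label{lem:code}
Suppose that $w'$ is given by a program and is cut into $m$ subwords. Suppose
that each is a single letter, or a specified variant of a subword of a word for
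which we have a program and whose code is given by a renaming program. Then we
can find in polynomial time $O(m)$ further instructions that give a renaming
program for the code of $w'$.
\end{lemma}
\begin{proof}
Deleting letters that are not turning does not affect the division into runs,
and the condition on names ensures that it does not affect the counts $k$. So,
apart from at most two at the beginning, the code entries in a variant are the
renamed entries of the original subword. The remaining entries, and the
positions at which to cut the old codes, are computed by Lemma~\ref{lem:query}.
(To count turning letters in this way, we keep them marked. In all our
applications they will be recognisable from the letters themselves, apart from
a short explicit list.)
\end{proof}

\section{The geometry of splitting sequences}\label{sec:geom}

\subsection{Maximal rectangles}
Let $x$ and $y$ be triangulations of opposite types, say $p$ and $q$. Separate
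the ends of their arcs slightly along $\partial S$, and put them in minimal
position. Take a unit square for each crossing, with $x$ running vertically and
$y$ horizontally, and glue the squares along the arcs. This makes $S$ into a
flat surface. Each $C_i$ consists of a horizontal side, which we identify with
$p_i$, and a vertical side, which we identify with $q_i$.

The peripheral arcs of $y$ cut off every corner of every triangle of $x$. So
each triangle of $x$, and likewise each triangle of $y$, contains exactly one
singular point, with cone angle $3\pi$. The three horizontal \emph{prongs} at
this point run to the corners of its $y$-triangle, and the three vertical
prongs to the corners of its $x$-triangle. No prong meets another singular
point.

A \emph{maximal rectangle} is a rectangle in the universal cover, with
horizontal and vertical sides, that is maximal subject to having no singular
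point in its interior. We take these up to deck transformations. Each side
either contains one singular point or lies in the boundary. The \emph{pin} of
the side is that singular point, or else the relevant $p_i$ or $q_i$. The
\emph{name} of the pin is the prong that enters the rectangle there, or else
the symbol $\partial$. The \emph{old diagonal} joins the top and bottom pins,
and the \emph{new diagonal} joins the left and right pins.

Starting with $\tau_x$, split large branches so as to keep carrying $y$. We call
these splits \emph{events}. They are partially ordered by the relations saying
that one event produces a switch or stop that another uses. An \emph{ideal} is
a downward closed set of events. Note that the switches of $\tau_x$ correspond
to the horizontal prongs, and the sides of its trigons to the vertical prongs.

\begin{proposition}\label{prop:rect}
The events for $(x,y)$ correspond bijectively to the maximal rectangles. The
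left and right pins correspond to the ends of the branch that is split, and the
top and bottom pins to the sides of the two adjacent complementary regions. The
events for $(y,x)$ are the same rectangles in the opposite order.
\end{proposition}
\begin{proof}
Each complementary region of a track corresponds to a singular point or to some
$p_i$. We claim that each switch or stop has an associated rectangle without
interior singular points, such that the two regions beside its large
half-branch lie on the top and bottom sides, and its own singular point (or
$q_i$) lies on the vertical side behind it. The arcs of $y$ through the
half-branch are those through the rectangle. For $\tau_x$ these rectangles are
the strips of squares along the arcs of $x$.

The rectangles at the two ends of a large branch have the same top and bottom
pins, so their union is a maximal rectangle $R$. If both ends are switches,
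then the left and right pins have different heights, and this determines the
type of the split. The rectangles for the resulting switches or stops are
obtained by cutting $R$ horizontally through a singular pin on a vertical side,
and keeping a part that meets the opposite pin. This proves the claim.

Thus $R'$ directly follows $R$ precisely when it is obtained by making such a
cut and then extending the part horizontally beyond the pin. Starting from a
strip, this procedure lists all the maximal rectangles pinned by a given
horizontal prong. The other maximal rectangles are the strips along the arcs of
$y$, and they correspond to the finished branches. This gives the bijection.
Finally, $R$ is recovered from $R'$ by cutting vertically through the same
singular point and extending vertically. So exchanging $x$ and $y$ reverses the
order.
\end{proof}

The \emph{new colour} of an event is its type. Its \emph{old colour} is the type
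of the split that created its branch, or $\sE$ if the branch belongs to
$\tau_x$. In the last case the event is an \emph{entry}; equivalently, its top
or bottom pin is some $p_i$. There are $O(n)$ entries and exits, and the exits
form an upward closed set. A colour other than $\sE$ records the sign of the
slope of the corresponding diagonal.

The \emph{letter} of an event consists of its two colours and the names of its
four pins, up to rotation by $\pi$. So there are $O(n^4)$ letters. We write
$W(x,y)$ for any word that lists the letters of all events in a compatible
order. Then $W(y,x)$ is obtained by reversing $W(x,y)$ and exchanging horizontal
with vertical, old with new, and $\sL$ with $\sR$. Events with the same letter
share a prong and so are comparable. Hence an ideal is determined by its Parikh
vector.

The \emph{word of a horizontal prong} $s$ lists, for the events pinned by $s$,
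the name of the opposite pin (the \emph{partner} of $s$) and the new colour.
The words of the vertical prongs are defined in the same way from $W(y,x)$. By
the splitting rule, the old colour of an event that is not an entry is the new
colour of the previous event on each of its horizontal prongs. Call an event a
\emph{fan} if its colours are both $\sL$ or both $\sR$. It follows, using the
symmetry, that
\begin{equation}\label{eq:fan}
\text{a fan is not a turning letter on any of its four prongs,}
\end{equation}
whereas every other event, except possibly an entry or exit, is a turning
letter on all of them.

\subsection{Sections}
Let $I$ be an ideal. Let $\gamma_I$ be the track obtained from $\tau_x$ by the
events in $I$, and $\alpha_I$ the track obtained from $\tau_y$ by the events
outside $I$. The arcs of $x$, the vertical prongs and $\partial S$ cut $S$ into
triangles whose vertices are the singular points and the points $p_i,q_i$. Each
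event flips its old diagonal to its new diagonal, and we let $\Theta_I$ be the
result of the flips in $I$.

The triangles of $\Theta_I$ are the triples of pins shared by an event in $I$
and a direct successor outside $I$, together with the initial triples not yet
used and the final triples already produced. This description is symmetric, so
both tracks are dual to $\Theta_I$. The unfinished branches of $\gamma_I$ cross
the edges with no end at a $q_i$, and those of $\alpha_I$ cross the edges with
no end at a $p_i$. We call $(\Theta_I,\gamma_I,\alpha_I)$ the \emph{section}
at $I$.

\begin{lemma}\label{lem:exchange}
Write $W(x,y)=UV$, where $U$ lists the ideal $I$. Suppose that $\gamma_I$
carries a triangulation $y'$ and $\alpha_I$ carries a triangulation $x'$. Then,
up to renaming, there are words $U',V'$ with
\[ W(x,y')=UV',\qquad W(x',y)=U'V,\qquad W(x',y')=U'V', \]
and the section between the two factors is the same in all four cases.
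\end{lemma}
\begin{proof}
Since $\gamma_I$ carries $y'$, the events of $U$ begin $W(x,y')$. They determine
the section: $\Theta_I$ is obtained by the corresponding flips, and in each
triangle the large half-branch of $\alpha_I$ crosses the youngest edge. Now
apply the symmetric statement to $(x,y)$ and to $(x,y')$.

The splits after the section depend only on $\gamma_I$ and on the triangulation
that it carries. Their old colours add no dependence on $U$, because an edge
joining two singular points is crossed in each adjacent triangle by a small
half-branch of $\gamma_I$ or of $\alpha_I$, and its colour is determined by
whether that half-branch is left or right. The same applies before the section.
\end{proof}

\begin{lemma}\label{lem:finish}
Given $\gamma_I$, we can find in polynomial time a sequence of $O(n^3)$ splits
that turns it into a triangulation carried by $\gamma_I$. The same holds for
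$\alpha_I$.
\end{lemma}
\begin{proof}
Weighted triangulations are dense among the measures on $\tau_x$. Indeed, a
rational measure is a weighted system of arcs and closed curves, and we
approximate it by extending the arcs to a triangulation and twisting many times
about the curves. The positive measures on a track split from $\tau_x$ form an
open subset of the measures on $\tau_x$. So such a track carries a
triangulation if it has a positive measure, and linear programming decides
whether it has one.

Choose an unfinished branch at a stop, and an extreme ray of the cone of
measures that is positive on it. This ray is a single arc $\omega$. It passes
over no branch twice in the same direction, since otherwise we could subtract a
closed train path from it. Now split large branches on $\omega$ so that the
track still carries $\omega$ and has a positive measure. This is possible, as we
see by following a generic positive measure close to $\omega$.

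There are $O(n)$ passages of $\omega$ through switches, each pointing forwards
or backwards along $\omega$. Every split removes a passage or exchanges two that
point towards each other. So $\omega$ is a finished branch after $O(n^2)$
splits. We repeat this at most $5n-1$ times.
\end{proof}

\subsection{A section determined by short subpaths}
Let $\Gamma$ be the dual graph of some triangulation, with each terminal edge
forked so that it has leaves at both $p_i$ and $q_i$. Arcs of either type are
reduced paths in $\Gamma$, and peripheral arcs have length at most $20n$.

\begin{proposition}\label{prop:near}
Let $M\ge20n$, and suppose that $x$ and $y$ have no common subpath of length
greater than $M$ in $\Gamma$. Then there is an ideal $I$ for $(x,y)$ such that
$\gamma_I$ carries every triangulation $y'$ of the same type as $y$ whose
subpaths of length at most $20M$ are subpaths of $y$, and the corresponding
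statement holds for $\alpha_I$ and $x$.
\end{proposition}
\begin{proof}
We work in the universal cover, where arcs are geodesics in a planar tree. Arcs
that cross have a common vertex, and so does any finite family of arcs that
meet in pairs.

Let $I$ consist of the maximal rectangles whose $y$-arcs have no common vertex.
It is an ideal, because the set of $y$-arcs through a rectangle shrinks as we go
up in the order. If $R\in I$, then two of its $y$-arcs are disjoint. All its
$x$-arcs contain the path between these two, and so have a common vertex.

The $x$-triangle and the $y$-triangle at a singular point are tripods, with
centres $c_x$ and $c_y$, and their ends alternate around the boundary. If
$c_x\ne c_y$, then two $y$-ends lie beyond $c_y$ as seen from $c_x$, and hence so
does an $x$-end. So an $x$-arc contains the path from $c_x$ to $c_y$. By symmetry
so does a $y$-arc, and therefore $d(c_x,c_y)\le M$. A side of one triangle and a
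side of the other that crosses it meet on this path, and their intersection has
diameter at most $M$. So it lies within $2M$ of both centres. We take $c_y$ as
the \emph{location} of the singular point, and locate $p_i,q_i$ at the
corresponding leaves.

We claim that the ends of an edge $\varepsilon$ of $\Theta_I$ have locations
within $4M$ of each other. This is clear for edges in $\partial S$. Otherwise
consider all arcs of $x$ and $y$ that cross $\varepsilon$; if $\varepsilon$ is a
prong, add an arc that runs alongside it. If some $y$-arc crosses $\varepsilon$,
then $\varepsilon$ is the old diagonal of a rectangle outside $I$. If some
$x$-arc does, then it is the new diagonal of a rectangle in $I$. Every $x$-arc
in the family crosses every $y$-arc in it. So the family has a common vertex
$v$. At a singular end of $\varepsilon$ the family contains a side of each of the
two triangles, and at any other end it contains the peripheral arc around that
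end. So $v$ is within $2M$ of both locations, as claimed.

Let $\omega$ be a lifted arc of $y'$. Label each complementary region of the
lift of $\gamma_I$ by the side of $\omega$ on which its location lies; for a
location on $\omega$, use the direction of the third edge. Call a branch
\emph{separating} if its two regions have different labels. If $\omega$ were an
arc of $y$, then the separating branches would be exactly those of its train
path.

The locations around any one switch, branch or stop, including $q_i$ in the last
case, form a set of diameter at most $8M$. If both labels occur there, then the
set lies within $8M$ of a vertex of $\omega$. Some lifted arc of $y$ agrees with
$\omega$ within distance $10M$ of that vertex, and it gives the same labels. So
the finitely many separating branches form disjoint train paths. These end only
at the ends of $\omega$, and exactly one ends at each. There are no closed train
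paths in the cover, so they form a single path homotopic to $\omega$. Thus
$\gamma_I$ carries $y'$. For $\alpha_I$ we argue in the same way, using $c_x$ as
the location.
\end{proof}

\section{Some constructions of programs for splitting sequences}
\label{sec:constr}

A \emph{description} of $W(x,y)$ consists of a program for this word, renaming
programs for the codes of the words of all prongs, and the combinatorial types
of $x$ and $y$, with $C_0$ distinguished and with the name of the prong that
ends at each corner. It is unchanged if a homeomorphism is applied to both $x$
and $y$, and it gives a description of $W(y,x)$.

We store all programs in one list. The \emph{cost} of a construction is the
number of instructions that it adds permanently. \emph{Running times will be
polynomial in the size of the list, but costs will be independent of it.} We
use Lemma~\ref{lem:query} without further mention. By \eqref{eq:fan} and the
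remark after it, this lemma also counts and locates turning letters.

\begin{lemma}\label{lem:ideal}
The following can be done in polynomial time.
\begin{itemize}
\item[(i)] Given a program for a splitting sequence and a bound $m_s$ for each
switch $s$, find the largest ideal without exits that has at most $m_s$ events
on each $s$.
\item[(ii)] Given a description of $W(x,y)$ and an ideal $I$, find the section
at $I$ and, at cost $\poly(n)$, programs and codes for the factors in
$W(x,y)=UV$, where $U$ lists $I$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) An event is excluded if it is an exit, exceeds a bound, or follows an
excluded event on one of its switches. Scan the word from the left, jumping to
the next position at which a further switch has an excluded event. There is at
most one jump for each switch.

(ii) The word $U$ retains the first $k_a$ occurrences of each letter $a$. Cut the
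word at these positions and erase the unwanted letters from each piece, and do
likewise for $V$. The word of each prong is cut once, so Lemma~\ref{lem:code}
gives the codes.

Suppose first that $I$ has no exits. The right half-branch of a switch was
created by its last $\sL$-event, and the left one by its last $\sR$-event; if
there is no such event, then it comes from $\tau_x$. The large half-branch was
handed over by its last partner. These data give the section. Any exits in $I$
can then be performed one at a time.
\end{proof}

\begin{lemma}\label{lem:meet}
Let $u,v$ be splitting sequences without exits from the same track, given by
programs, together with renaming programs for the codes of the switches. Then we
can find their largest common ideal in polynomial time.
\end{lemma}
\begin{proof}
The largest common ideal $J$ is obtained by repeatedly removing an event that
can come first in both sequences. Let $u_s,v_s$ be the words of a switch $s$,
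and suppose that $J$ has $j_s$ events on $s$. Use Lemma~\ref{lem:lcp} to find the
least position $r_s$, in $u_s$ or in $v_s$, of a turning letter whose entry lies
beyond the common prefix of the codes. Put $r_s=\infty$ if there is none, and
let $m_s=\min(|u_s|,|v_s|,r_s-1)$. The first $j_s$ letters of the two words
agree, so $m_s\ge j_s$.

Consider a minimal event of $u$ outside $J$, and let $s$ be one of its switches.
We claim that $m_s=j_s$. This is clear if $|v_s|=j_s$. Otherwise the next event
of $v$ on $s$ splits the same branch, with the same partner $t$ and the other
type. If $j_s=0$, then the first code entries differ. If not, then exactly one
of the two letters is turning, with entry $(t,\epsilon,k)$, say. The next entry
in the other code, if there is one, has a different name or a count greater
than $k$. In both cases $r_s=j_s+1$, which proves the claim. So
Lemma~\ref{lem:ideal}(i), applied to $u$ and the bounds $m_s$, returns $J$.
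\end{proof}

\begin{lemma}\label{lem:flip}
If $x'$ is obtained from $x$ by a flip, then a description of $W(x,y)$ can be
converted into one of $W(x',y)$ in polynomial time and at cost $\poly(n)$.
\end{lemma}
\begin{proof}
Begin each sequence by splitting the branch across the diagonal of the flipped
quadrilateral. The arcs of $y$ cross the quadrilateral in five classes, of which
four cut off corners, and both tracks now have a branch for each class. Let $B$
be the new branch, which carries the fifth class. At each end of $B$, three
branches $A,B,C$, listed from left to right, merge through a switch $s$ between
$A$ and $B$ and a switch $s'$ between $B$ and $C$. We call the switch at which
all three have merged the \emph{leader}, and the other the \emph{trailer}. The
tracks for $x$ and $x'$ differ only in that leader and trailer are exchanged at
both ends of $B$. We use this to identify the names.

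Consider any two tracks that differ by one such exchange. When the leader meets
a switch $t$ or a stop, the splitting rule gives the following corresponding
events.
\[
\begin{array}{l|l}
s\text{ leads}&s'\text{ leads}\\ \hline
\sR(s,t)&\sR(s',t)\,\sR(s,t)\\
\sL(s,t)\,\sL(s',t)&\sL(s',t)\\
\sL(s,t)\,\sR(s',t)&\sR(s',t)\,\sL(s,t)\\
\sE(s)\,\sE(s')&\sE(s')\,\sE(s)
\end{array}
\]
The first three rows are the cases in which $t$ passes into $A$, $C$ and $B$.
After either of the first two rows the tracks still differ by the exchange.
After either of the last two they coincide, and we call that row the
\emph{resolution}. Until then the trailer has no events other than those shown,
and a second event in a row can be moved to a position directly after the first.

The first events in a row have the same top and bottom names and the same old
colour. In a second event, one of these two names is replaced by a side of $B$.
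Corresponding branches have the same colours, apart from $B$ and the branch
joining $s$ to $s'$.

So we obtain the new word as follows. Locate the resolution, which is the first
event of the trailer whose type differs from that shown in the first two rows.
Erase the earlier events of the trailer, apply the substitution given by the
table to the prefix before the resolution, and replace the resolution. Do this
at each end of $B$ in turn, and correct the old colours of the
\emph{exceptional} events. These are the initial split, the next event of each
trailer, the resolutions, and the split of $B$.

It remains to find the codes. An inserted or deleted event that is not
exceptional splits a branch created in an earlier occurrence of the same row, so
it is a fan. Its horizontal prongs include a trailer, and its vertical prongs
include the side of $B$ that continues along the branch joining that trailer to
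its leader. Neither of these two prongs has any other events before the
resolution, apart from exceptional ones. For the side of $B$, this is because
$B$ is not large, and any switch that has joined the side beyond the other end of
$B$ points towards $B$.

Now cut the old and new words of each prong at the exceptional events. Also cut
them where the letters whose partner is a leader, a trailer or a side of $B$ pass
from before to after a resolution. This gives $O(1)$ pieces. On a trailer or a
side of $B$, a piece before the relevant resolution has no turning letters, by
\eqref{eq:fan}, and so is a variant of the empty word. In the other pieces, an
inserted or deleted letter has as partner a trailer or a side of $B$, and by
\eqref{eq:fan} no turning letter in the piece has that partner. The remaining
letters agree, once the old leaders have been renamed as the new ones. So each
new piece is a variant of an old piece, taken from the old leader's word in the
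case of a new leader. Lemma~\ref{lem:code} completes the proof.
\end{proof}

\begin{lemma}\label{lem:twist}
Suppose that two triangles of $x$ form an annulus, and let $T$ be the Dehn twist
about its core. Given $j$ in binary, a description of $W(x,y)$ can be converted
into one of $W(T^jx,y)$ in polynomial time and at cost $\poly(n)$.
\end{lemma}
\begin{proof}
Flipping the two arcs that cross the annulus gives $Tx$ and $T^{-1}x$. The core
is a circle in $\tau_x$ with two switches on each side. Suppose that an arc of
$y$ goes round it at least ten times, so that the first few splits on the circle
must preserve it. Splitting its two large branches brings the switches on each
side face to face, and two more splits remove one switch from each side. The
remaining two switches point towards each other, since the arc has to enter and
leave the circle. They are split against each other $k\ge2$ times with the same
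type before the circle is broken, and each of these splits changes the track by
the same twist $T^{\delta}$, with $\delta=\pm1$.

So $W(x,y)=Ua^{k-1}V$, where $|U|=5$ and $a$ is a fan. For any $k'\ge2$, the
track reached from $T^{\delta(k-k')}x$ by $Ua^{k'-1}$ is the one reached from $x$
by $Ua^{k-1}$. Hence
\[ W(T^{\delta(k-k')}x,y)=Ua^{k'-1}V, \]
and Lemmas~\ref{lem:ideal} and~\ref{lem:code} give a description of this word.

Some arc of $y$ crosses the annulus. The number of its turns relative to $T^ix$
is $|i-i_0|+O(1)$ for some $i_0$, and in the situation above it is also
$k+O(1)$. So we can reach $T^jx$ by at most two changes of exponent and a bounded
number of flips.
\end{proof}

\begin{proposition}\label{prop:base}
Let $x'$ have the same type as $x$, and be given relative to $x$ by SLPs of size
$k$. Then a description of $W(x,y)$ can be converted into one of $W(x',y)$ in
polynomial time and at cost $\poly(n,k)$.
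\end{proposition}
\begin{proof}
We use two known results. First, triangulations that cross $r$ times are joined
by at most $r$ flips, each of which reduces the number of crossings \cite{DP}.
Second, let $\Delta_{ij}$ be the half twist of the strands $i,\dots,j$. From the
coordinates of the curve diagram of a braid, crossing the axis of the disc $r$
times, the algorithm of Dynnikov and Wiest \cite{DW} writes the braid as a
product of powers $\Delta_{ij}^{\,l}$ with $\sum\log_2(|l|+1)=O(n\log r)$, in
time polynomial in $n$ and $\log r$. (See also \cite{LY} for general surfaces.)

Fix a standard triangulation $x_0$ of the given type, which crosses its images
under the Artin generators, and the round curves, polynomially many times. By
following a spanning tree of $\Gamma_x$, we find disjoint arcs from $C_0$ to the
holes, and hence an image of $x_0$ under $G$ that crosses $x$ polynomially many
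times. We do the same for $x'$. By Lemma~\ref{lem:flip}, we may therefore assume
that $x=x_0$ and $x'=gx_0$, where the action of $g\in G$ on paths is given by
SLPs of polynomial size.

By (P2) we can compute the curve diagram of the underlying braid, and $\log r$
is polynomial. Each $\Delta_{ij}^2$ is a Dehn twist about a round curve. So we can
write $g$ as a product of polynomially many Artin generators and powers of twists
about round curves and boundary curves. The exponents of the boundary twists are
found by a further use of (P2).

We pass from $hx_0$ to $hfx_0$ for each factor $f$ in turn. A generator needs
polynomially many flips. For a twist power, note that there are marked points on
both sides of the curve, because $S$ is planar. So polynomially many flips make
the curve the core of an annulus of two triangles. We apply
Lemma~\ref{lem:twist} and flip back.
\end{proof}

\begin{lemma}\label{lem:approx}
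Given a description of $W(x,y)$ and an integer $\lambda\ge2$, we can find in
polynomial time a triangulation $y'$ whose subpaths of length at most $\lambda$
in $\Gamma_x$ are subpaths of $y$, and which is given relative to $x$ by SLPs of
size $\poly(n,\log\lambda)$.
\end{lemma}
\begin{proof}
The \emph{width} of an event is that of its rectangle. Widths do not decrease as
we go up in the order. Consider an event that is neither an entry nor an exit,
with left switch $s$ and right switch $t$. The edges from $s$ and $t$ to the top
pin were created by the last $\sR$-event on $s$ and the last $\sL$-event on $t$.
So its width is the sum of the widths of those two events.

Among $18n$ consecutive turning letters on $s$, not counting entries or exits,
some partner $t$ occurs three times. These events are turning letters on $t$
too, so both colours occur on both switches between the first and second of
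them, inclusive. Hence the third is at least twice as wide as the first. So
there is $H=O(n\log\lambda)$ such that any turning letter after the $H$-th on a
switch, other than an exit, has width greater than $\lambda$.

Let $I$ be the largest ideal without exits that has at most $H$ turning letters
on each switch, and obtain $y'$ from $\gamma_I$ by Lemma~\ref{lem:finish}. Every
large branch of $\gamma_I$ that joins two switches has width greater than
$\lambda$. So $(x,y)$ and $(x,y')$ have the same events of width at most
$\lambda$, apart from exits.

These events determine the subpaths of length at most $\lambda$, by induction on
length. All reduced paths of length $2$ occur. If $ew$ and $we'$ occur, where
$e,e'$ are edges, then so does $ewe'$, unless $w$ has two extensions at each end.
In that case the arcs through $w$ fill a maximal rectangle of width $|w|$, and
the type of that event says which three of the four extensions occur.

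It remains to give $\gamma_I$ relative to $x$. All but $O(nH)$ events of $I$ are
fans, so it is enough to treat a sequence of consecutive fans. In such a
sequence each switch has events of only one type. The large and right
half-branches of the switches of type $\sL$ link them into disjoint paths and
circles, and each event exchanges two neighbours that point towards each other.
On a path each pair meets at most once. On a circle each switch meets those
pointing the other way in cyclic order, so the numbers of meetings of such pairs
differ by at most $2$; and letting every such pair meet once performs a Dehn
twist. The same holds for type $\sR$. So the sequence amounts to $O(n)$ twist
powers and $O(n^2)$ splits. We read these from its Parikh vector. Each full twist
increases the widths, so we may first discard from $I$ all events of width
greater than $\lambda$, computing widths as we proceed. This does not affect the
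preceding paragraphs, and then all exponents are at most $\lambda$.
\end{proof}

\section{Cancelling two splitting sequences}\label{sec:cancel}

Removing the largest common ideal of two sequences does not remove all
cancellation. They may disagree about one very thin branch, and then agree on
the rest of the track for an exponentially long time. So we follow them along a
shrinking common subtrack.

\begin{proposition}\label{prop:cancel}
Let descriptions of $W(b,a)$ and $W(b,c)$ be given, and suppose that no subpath
of $a$ in $\Gamma_b$ is the $(K+1)$-th power of a closed path. Then, in
polynomial time and at cost $\poly(n)$, we can construct descriptions of $W(m,a)$
and $W(m,c)$, for a triangulation $m$ such that the common subpaths of $a$ and
$c$ in $\Gamma_m$ have length at most $(K+1)2^{\poly(n)}$.
\end{proposition}
\begin{proof}
We maintain an ideal without exits in each sequence, with tracks $\gamma^a$ and
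$\gamma^c$. We also maintain an explicit drawing of both tracks on $S$, up to
homeomorphism, in which they coincide along a subtrack $\kappa$ and otherwise
cross transversely. The subtrack $\kappa$ is a union of closed train paths, and
\begin{itemize}
\item[$(*)$] every closed train path of $\gamma^a$ that is homotopic to one of
$\gamma^c$ lies in $\kappa$.
\end{itemize}
Initially both tracks are $\tau_b$, and $\kappa$ is the union of its closed train
paths.

A switch of either track that lies on $\kappa$ is \emph{heavy} if both its small
half-branches are in $\kappa$, and \emph{light} otherwise. We regard $\kappa$ as
a track whose switches are the heavy ones. Let $\Phi$ be the number of heavy
switches, plus the number of switches of $\gamma^a$ on $\kappa$, plus that number
for $\gamma^c$. Then $\Phi=O(n)$, and it will never increase.

Call a split of two switches on $\kappa$ \emph{harmless} if each of them that is
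light keeps its half-branch outside $\kappa$. A harmless split of two heavy
switches splits $\kappa$. Any other harmless split leaves $\kappa$ unchanged and
moves light switches along its sides.

Note that a closed train path in $\kappa$ that meets a heavy switch contains a
large branch of $\kappa$. For otherwise all the heavy switches along it would
point the same way. A train path joining it could then never leave, and so could
not be closed.

We use two kinds of step. After each one we replace $\kappa$ by the union of its
closed train paths, and separate the two tracks along the discarded branches.

\smallskip\noindent\emph{A slow step.}
Let $e$ be a large branch of $\kappa$, with ends $s,t$. There are four
\emph{routes} of $\kappa$ through a disc neighbourhood of $e$. In $\gamma^a$,
perform events on the path from $s$ to $t$ for as long as all four routes are
still carried. Each event but the last exchanges two switches that point towards
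each other on this path, or removes one from it, so there are $O(n^2)$ of them.

If the last event involves two light switches, then no route survives. If it
involves one, then two routes with a common end survive. If it involves $s$ and
$t$, then three survive, and they form a split of $e$. Do the same in $\gamma^c$,
and retain in $\kappa$ the routes that survive in both. Their union has the same
shape in both tracks, so we can draw the tracks in the disc to coincide along it,
with $O(n^2)$ new crossings. Clearly $(*)$ is preserved.

The number of heavy switches falls unless both tracks perform the same split of
$e$. An event that is not harmless either destroys a route or, if it involves two
light switches on the same side, removes one of them from $\kappa$. So $\Phi$
falls unless all the events are harmless and the same split of $e$ results.

\smallskip\noindent\emph{A fast step.}
Let $\kappa_0$ be the union of the components of $\kappa$ that are not circles,
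and let $P$ be a regular neighbourhood of $\kappa_0$. We take this step only if
every boundary curve of $P$ passes a cusp of $\kappa_0$.

In what remains of each sequence, find the largest ideal consisting of harmless
events on $\kappa_0$. We use Lemma~\ref{lem:ideal}(i), stopping each light switch
before its first event of the wrong type and allowing no events for switches off
$\kappa_0$. Erase the events that involve a light switch. This leaves two
splitting sequences of $\kappa_0$.

The events of a light switch all have the same type, so all but $O(n)$ of the
erased events are fans. Cut the word of a heavy switch at these exceptions. By
\eqref{eq:fan}, the turning letters in each piece have heavy partners, whereas
the erased letters have light partners. So Lemma~\ref{lem:code} gives the codes
of the two sequences, and Lemma~\ref{lem:meet} gives their largest common
ideal $J$.

Advance each track by the largest harmless ideal whose splits of $\kappa_0$ lie
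in $J$. This performs all of $J$. Indeed, if a split in $J$ is available in the
current subtrack, then the only events still needed before it are those that move
light switches off its branch, and they lie in the harmless ideal. Property
$(*)$ is preserved, because both tracks undergo the same splits of $\kappa_0$.

All these events take place inside $P$. Each light switch stays on the same side
of the subtrack, between the same two cusps, and the light switches of one track
keep their order along each side. The sides are intervals, so the attachments are
determined up to isotopy. We therefore keep the drawing outside $P$, and draw the
new subtrack inside $P$, matching up the cusps by name. Then we reconnect the
light switches along the sides. This adds $O(n^2)$ crossings.

\smallskip\noindent\emph{Termination.}
Suppose that $\kappa_0$ is not empty. If some boundary curve of $P$ passes no
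cusp, then it is a closed train path, and so contains a large branch. We take
slow steps on this curve. Each step that preserves $\Phi$ reduces its number of
branches, so $\Phi$ falls within $O(n)$ steps. Otherwise we take a fast step and,
if $\Phi$ has not fallen, a slow step. Then $\Phi$ falls, since otherwise the slow
step would extend $J$. So after $O(n^2)$ steps $\kappa$ is a disjoint union of
circles, and the drawing still has size $\poly(n)$. We keep only the drawing and
the two final ideals.

\smallskip\noindent\emph{The triangulation $m$.}
Apply Lemma~\ref{lem:finish} to the tracks $\alpha_I$ of the two final sections,
and obtain triangulations $m$ and $m'$. Lemmas~\ref{lem:exchange},
\ref{lem:ideal} and~\ref{lem:code} give descriptions of $W(m,a)$ and $W(m',c)$.
The two short splitting sequences and the drawing give $m$ relative to $m'$ by
SLPs of size $\poly(n)$. So Proposition~\ref{prop:base} gives $W(m,c)$ at cost
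$\poly(n)$.

The same data send each branch of $\gamma^a$ and $\gamma^c$ to a path of length
at most $2^{\poly(n)}$ in $\Gamma_m$. Subdivide the branches accordingly. An arc
of $a$ in $\Gamma_m$ is the free reduction of the image of its train path, so each
of its edges comes from a directed edge of the subdivided $\gamma^a$. The same
holds for $c$. Thus each position in a common subpath determines one of
$2^{\poly(n)}$ pairs of directed edges.

Between two positions with the same pair, the two train paths are closed and
homotopic. By $(*)$, the first of them goes round a circle of $\kappa$. It does so
at most $K$ times, because this circle maps to a closed train path of $\tau_b$.
So each pair occurs at most $K+1$ times, which gives the required bound.
\end{proof}

\section{The final step}\label{sec:final}

\begin{theorem}\label{thm:mult}
Let descriptions of $W(a,b)$ and $W(b,c)$ be given, together with $K\ge2$ as in
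Proposition~\ref{prop:cancel}. Then we can construct a description of
$W(a,\rho c)$ in polynomial time and at cost $\poly(n,\log K)$.
\end{theorem}
\begin{proof}
Reverse the first sequence and apply Proposition~\ref{prop:cancel}. We obtain
$W(m,a)$ and $W(m,c)$, and a bound $M\ge20n$ on the lengths of common subpaths,
with $\log M=\poly(n,\log K)$. Lemma~\ref{lem:approx}, with $\lambda=20M$, gives
approximations $a'$ and $c'$ to $a$ and $c$.

Put $z=\rho c$ and $z'=\rho c'$. Fork the terminal edges of $\Gamma_m$ in the
direction of $\rho$, so that the arcs of $z,z'$ follow the same paths as those of
$c,c'$, apart from their first and last edges. By Proposition~\ref{prop:near},
there is a section for $(a,z)$ whose tracks carry $z'$ and $a'$. By
Lemma~\ref{lem:exchange}, it is also the section at an ideal $I_0$ for $(a',z')$,
and its tracks carry $z$ and $a$.

Next we construct three descriptions by Proposition~\ref{prop:base}. We obtain
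$W(z',a)$ from $W(m,a)$, and reverse it to get $W(a,z')$. We obtain $W(a',z)$
from $W(\rho m,z)$, which has the same description as $W(m,c)$. We obtain
$W(a',z')$ from $W(c',z')$, which can be written down directly because its flat
surface has polynomially many squares. The total cost is $\poly(n,\log K)$.

Let $I$ be the largest common ideal of $W(a',z')$ and $W(a',z)$. We find it by
applying Lemma~\ref{lem:meet} to the events other than exits, and then adding
all exits that become available. The track $\gamma_I$ carries $z$. Since
$I\supseteq I_0$, the track $\alpha_{I_0}$ is obtained from $\alpha_I$ by
splitting, so $\alpha_I$ carries $a$. Hence Lemma~\ref{lem:exchange} gives
\[ W(a',z')=U'V',\quad W(a',z)=U'V,\quad W(a,z')=UV',\quad W(a,z)=UV, \]
where $U'$ lists $I$. The names are matched through the corners of $a'$ and $z'$.
We know the Parikh vectors of $U'$ and $V'$, so Lemma~\ref{lem:ideal}(ii)
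extracts $V$ and $U$. Finally Lemma~\ref{lem:code} gives the codes for $UV$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Let $x_0$ be the standard triangulation of type $p$, and put $y_0=\rho^{-1}x_0$.
For each braid $g$ defined by an instruction of the input, we construct a
description of $W(x_0,gy_0)$. For a generator we do this directly. For a product
$gh$, apply $g\rho^{-1}$ to the pair $(x_0,hy_0)$. This shows that the
description for $h$ is one of $W(gy_0,gh\rho^{-1}y_0)$. So
Theorem~\ref{thm:mult}, with $a=x_0$ and $b=gy_0$, gives $W(x_0,ghy_0)$.

We need a value for $K$. A flip changes the dual graph by collapsing an edge and
expanding another. If a reduced path contains a $k$-th power of a closed path
before the flip, then it contains a $(k-1)$-th power afterwards. The arcs of $x_0$
have length $O(n)$ in $\Gamma_{y_0}$, and $gy_0$ is at most $2^N\poly(n)$ flips
from $y_0$. So we can take $K=2^N\poly(n)$.

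Thus each of the at most $N$ products has cost $\poly(n,N)$, and the whole list
has polynomial length. Every exponent in it is at most the length of an earlier
word plus a number with $\poly(n,N)$ bits. So all integers have polynomially many
bits, and the total time is polynomial.

An element $g\in G$ is trivial precisely when $gy_0=y_0$, that is, when
$W(x_0,gy_0)$ and $W(x_0,y_0)$ have the same events. The second word has
polynomial length, so we can decide this.

For the order, let $e_1,\dots,e_n$ be the standard disjoint arcs from $q_0$ to
$q_1,\dots,q_n$, taken up to isotopies in which the inner end may slide round its
hole. Let $e_i$ be the first of these that is moved by a nontrivial braid $g$.
Then $g$ is $\sigma_i$-positive or $\sigma_i$-negative according to the side on
which $g(e_i)$ leaves $e_i$ \cite{DDRW}. To test whether $g$ moves $e_i$, attach a
further hole at $q_0$, so that $e_i$ defines a half twist in $B_{n+1}$. Then $g$
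fixes $e_i$ precisely when it commutes with this half twist, and we have just
shown how to decide that.

Having found $i$, choose a triangulation $y$ containing $e_i$, and a
triangulation $x$ with a triangle whose sides are the peripheral arc at $C_0$ and
two arcs from $p_0$ to $p_i$, one on each side of $e_i$. Construct $W(x,gy)$ by
Proposition~\ref{prop:base}. One horizontal prong runs from this triangle
directly to $C_0$. It separates the arcs of $gy$ that leave the triangle on the
left from those that leave it on the right. The description records the corner of
$gy$ at which this prong ends, and $g(e_i)$ has the same position among the ends
at $q_0$ as $e_i$ has in $y$. This determines the side.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Let $\sh$ be the endomorphism $\sigma_i\mapsto\sigma_{i+1}$ of $B_\infty$.
Evaluate terms by $\beta(x)=1$ and
\[ \beta(uv)=\beta(u)\,\sh(\beta(v))\,\sigma_1\,\sh(\beta(u))^{-1}. \]
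Dehornoy \cite{Deh94} proved that $u$ and $v$ are LD-equivalent precisely when
$\beta(u)=\beta(v)$, and that $u$ precedes $v$ precisely when
$\beta(u)^{-1}\beta(v)$ is positive in the braid order.

Suppose that $u$ and $v$ have $N$ distinct subterms altogether. Introduce a word
for $\sh^k(\beta(w))^{\pm1}$, for each subterm $w$ and each $k\ge0$ such that $k$
plus the height of $w$ is at most $N$. The displayed formula and its inverse
define these words by an SLP of size $O(N^2)$ over $B_{N+2}$. Now apply
Theorem~\ref{thm:A}.
\end{proof}

\end{document}
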